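\documentclass[a4paper,12pt]{amsart}

\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\rtg}{\Gamma(n,p)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gen}{gen}

\begin{document}

\title[The exact threshold for collapse]
{The exact threshold for collapse\\ of the random triangular group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{random group, collapse, sharp threshold, triangulation, hyperbolic group}

\subjclass[2020]{Primary: 20P05; secondary: 05C80, 20F05, 20F67}


\begin{abstract}
We prove that the random triangular group $\rtg$ passes from infinite to
trivial at $p=(c_*+o(1))n^{-3/2}$, where $c_*=\frac1{96}\cos^{-3/2}(2\pi/9)$.
For $p=cn^{-3/2}$ with $0<c<c_*$ we find the limiting probabilities that the
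group is hyperbolic and that it is torsion-free; both lie strictly between $0$
and $1$. This settles a conjecture of Antoniuk, Friedgut and {\L}uczak: the
critical constant they predicted exists, but their prediction of hyperbolicity
below it fails.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=\{s_1,\dots,s_n\}$ be a set of generators, and call the elements of
$S\cup S^{-1}$ \textit{letters}. Form a random set $R$ by selecting, independently
and with probability $p=p(n)$, each cyclically reduced word made of three letters.
The group $\rtg=\langle S\mid R\rangle$ is the \textit{random triangular group}.
An event holds \textit{asymptotically almost surely} (a.a.s.) if its
probability is $1-o(1)$ as $n\to\infty$.

The model goes back to \.Zuk~\cite{Z}. Like Gromov's density model~\cite{G}, it
changes from infinite and hyperbolic to trivial at density one half, which here
means $p=n^{-3/2+o(1)}$ (see \cite{Z} and Ollivier~\cite{O}). Antoniuk, {\L}uczak
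and \'Swi\c{a}tkowski~\cite{ALS} proved that $\rtg$ is a.a.s.\ trivial when
$p\ge 1.2\,n^{-3/2}$. They conjectured that it is a.a.s.\ infinite, and even
aspherical and hence torsion-free, when $pn^{3/2}$ is a small constant. Antoniuk,
Friedgut and {\L}uczak~\cite{AFL} then proved that collapse has a sharp threshold
$\tilde c(n)n^{-3/2}$, for an undetermined function $\tilde c(n)$. They also
showed that the group is a.a.s.\ infinite, torsion-free and hyperbolic for
$p=n^{-3/2-\omega/\log^{1/3}n}$ with $\omega\to\infty$; a parallel result for the
density model is due to Duchin et al.~\cite{D}. As far as we know these bounds
have not been improved, so that even $\tilde c(n)\to0$ had not been ruled out. It
was conjectured in~\cite{AFL} that there is a constant $c>0$ such that $\rtg$ is
a.a.s.\ infinite and hyperbolic for $p\le(c-\eps)n^{-3/2}$ and a.a.s.\ trivial
for $p\ge(c+\eps)n^{-3/2}$.

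Our main result locates the threshold exactly.

\begin{theorem}\label{th1}
Let
\[ c_*=\frac{1}{96\cos^{3/2}(2\pi/9)}=0.015536\ldots, \]
and let $\eps>0$ be a constant.
\begin{enumerate}
\item[(i)] If $p\ge(c_*+\eps)n^{-3/2}$, then a.a.s.\ $\rtg$ is trivial.
\item[(ii)] If $p\le(c_*-\eps)n^{-3/2}$, then a.a.s.\ $s_1$ and $s_2$ generate a
free subgroup of rank two in $\rtg$. In particular, $\rtg$ is a.a.s.\ infinite.
\end{enumerate}
\end{theorem}

Thus $\tilde c(n)\to c_*$, and the conjecture of~\cite{AFL} is true if the word
`hyperbolic' is omitted. Our second result shows that it has to be omitted. For
$j\in\{0,1\}$ put
\[ \mu_j(c)=\sum_{\Sigma}\frac{(12\sqrt2\,c)^{|\Sigma|}}{|\Aut\Sigma|}. \]
The sum runs over the isomorphism types of triangulations $\Sigma$ of closed
connected surfaces of Euler characteristic $j$ with no vertex of degree one, and
$|\Sigma|$ is the number of triangles. Loops and multiple edges are allowed; see
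Section~\ref{sec2} for precise definitions.

\begin{theorem}\label{th2}
Suppose that $pn^{3/2}\to c$, where $0\le c<c_*$.
\begin{enumerate}
\item[(i)] A.a.s.\ $\rtg$ is hyperbolic relative to a subgroup which is a free
product of finitely many copies of $\Z$, $\Z/2\Z$, $\Z^2$ and the Klein bottle
group.
\item[(ii)] The probability that $\rtg$ is hyperbolic tends to $e^{-\mu_0(c)}$.
\item[(iii)] The probability that $\rtg$ is torsion-free tends to $e^{-\mu_1(c)}$.
\end{enumerate}
Both $\mu_0(c)$ and $\mu_1(c)$ are finite, and they are positive when $c>0$.
\end{theorem}

So $\rtg$ is a.a.s.\ infinite, torsion-free and hyperbolic whenever
$p=o(n^{-3/2})$, and this range cannot be extended. By (iii), the asphericity
conjecture of~\cite{ALS} fails for $\rtg$ as well.

The paper is organized as follows. In Section~\ref{sec2} we prove
Theorem~\ref{th1}(i). The constant $c_*$ comes from the growth rate of the number
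of triangulated discs without vertices of degree one. Above $c_*$, discs of
bounded size kill so many generators that a giant component argument like that
of~\cite{ALS} completes the collapse. The idea that such a threshold should be
governed by the enumeration of discs appears in the work of Luria and
Peled~\cite{LP}, who used it to bound from above the threshold for simple
connectivity of random $2$-complexes.

Section~\ref{sec3} contains the proof of Theorem~\ref{th1}(ii). The difficulty
lies in van Kampen diagrams which use a relator many times. As in Ollivier's
argument~\cite{O}, which is also the one used in~\cite{AFL}, we sort the relators
by multiplicity (for a recent relative of this method see~\cite{LM}). The new step
is to glue the relators of multiplicity at least $j$, one copy of each, into a
surface. An entropy inequality shows that if the diagram has short boundary then,
on average over $j$, these surfaces have short boundary and small genus. Such
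surfaces have essentially the same growth rate as discs, so a first moment bound
works all the way up to $c_*$. To pass from small diagrams to arbitrary ones we
cut along separators, in the manner of Lipton and Tarjan~\cite{LT}. The argument
leaves out a few small spheres, projective planes, tori and Klein bottles. These
do occur, and in Section~\ref{sec4} we derive Theorem~\ref{th2} by counting them.

\section{Proof of Theorem~\ref{th1}(i)}\label{sec2}

Throughout the paper we write
\[ N=2n,\qquad \lambda=6pN^{3/2},\qquad
\lambda_*=12\sqrt2\,c_*=\tfrac12\big(2\cos\tfrac{2\pi}9\big)^{-3/2}, \]
so that $p=cn^{-3/2}$ corresponds to $\lambda=12\sqrt2\,c$. Words which differ by
rotation or inversion impose the same relation. From now on a \textit{relator} is
a class of cyclically reduced words of length three under these operations, and
$R$ is the set of relators of which at least one word has been selected. Relators
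belong to $R$ independently, each with probability at most
$6p=\lambda N^{-3/2}$. For bounded $\lambda$ this probability is
$(1+o(1))\lambda N^{-3/2}$, unless the relator is the cube of a letter. We
picture each relator as a fixed triangle whose sides are directed and labelled by
generators.

A \textit{surface} is a finite family of triangles in which some disjoint pairs
of sides are glued, each pair in one of the two possible ways. Two sides of the
same triangle may be glued. Topologically this is a compact surface, possibly
disconnected or non-orientable. Its \textit{edges} are the glued pairs, called
\textit{interior edges}, and the remaining sides, called \textit{free}. An
isomorphism of surfaces is a bijection between their triangles, together with
bijections between the corners of corresponding triangles, which respects the
gluings. A triangle is \textit{folded} if two of its sides are glued so that their
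common corner becomes a vertex of degree one. A surface with no folded triangle is
\textit{fold-free}.

A \textit{diagram} is a surface in which each triangle is identified with a
relator, so that glued sides agree in generator and direction. It is a diagram
\textit{over} $R$ if its relators lie in $R$, and it is \textit{simple} if no
relator is used twice. Since relators are cyclically reduced, every diagram is
fold-free. A \textit{labelling} of a fold-free surface gives each edge a direction
and a generator, so there are $N$ choices per edge. It is \textit{injective} if
distinct edges get distinct generators, in which case it always defines a diagram.
A simple, injectively labelled diagram is determined by its set of relators,
because two of its sides are glued exactly when they carry the same generator.

Let $t_k$ be the number of isomorphism types of fold-free discs with $k$ triangles
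and exactly one free side, this side being given a direction.

\begin{lemma}\label{lem:discs}
The series $T(z)=\sum_k t_kz^k=z^3+6z^5+\cdots$ has radius of convergence
$\lambda_*$.
\end{lemma}

\begin{proof}
Define $w_k$ like $t_k$, but with folded triangles allowed. A disc counted by
$w_k$ with $j$ interior vertices has $k=2j-1$ triangles, and Krikun's
formula~\cite{K} (see also \cite[Section~2.1]{CL}) gives
$w_{2j-1}=\Theta\big(j^{-5/2}(12\sqrt3)^j\big)$. Hence $W_0(z)=\sum_kw_kz^k$ has
radius of convergence $z_0=432^{-1/4}$. We get rid of the folds by a standard
substitution.

By duality, $w_k$ counts the connected maps on the oriented sphere which have a
root vertex of degree one and $k$ other vertices, all of degree three. Folded
triangles correspond to loops. Let $W(z,y)$ be the generating function of such
maps in which non-root leaves are also allowed, with weight $z$ for each vertex of
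degree three and $y$ for each non-root leaf. Erasing a loop turns its vertex into
a leaf, and there is just one way to put the loop back. Inclusion--exclusion over
sets of loops therefore gives $T(z)=W(z,-z)$.

The trees counted by $W$ have generating function $u=y+zu^2$, so
$1-2zu=\sqrt{1-4zy}$. In any other map, delete non-root leaves repeatedly and
then suppress the vertices of degree two. This leaves a map counted by some $w_k$,
which has $(3k+1)/2$ edges. The original map is recovered, in a unique way, by
attaching along each edge a sequence of trees, each on the left or on the right.
Thus each edge contributes a factor $(1-2zu)^{-1}$, and
\[ W(z,y)=u+\sum_kw_kz^k(1-4zy)^{-(3k+1)/4}. \]
With $\psi(z)=z(1+4z^2)^{-3/4}$ we obtain
\begin{equation}\label{eq:T}
T(z)=\frac{1-\sqrt{1+4z^2}}{2z}+(1+4z^2)^{-1/4}\,W_0(\psi(z)).
\end{equation}

We have $\psi'>0$ on $[0,1/\sqrt2)$, and this interval contains $\lambda_*$. The
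number $\theta=2\cos(2\pi/9)$ satisfies $\theta^3+1=3\theta$, and
$4\lambda_*^2=\theta^{-3}$. Hence
$(1+4\lambda_*^2)^3=27\theta^{-6}=432\lambda_*^4$, that is,
$\psi(\lambda_*)=z_0$. By Pringsheim's theorem, a power series with non-negative
coefficients is singular at its radius of convergence. So $W_0$ is singular at
$z_0$, and \eqref{eq:T} shows that $T$ continues analytically along
$[0,\lambda_*)$ and is singular at $\lambda_*$. Pringsheim's theorem, now applied
to $T$, completes the proof.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $\lambda>\lambda_*$ and $K>0$ be constants. Then a.a.s.\ at least $K\sqrt N$
letters are trivial in $\rtg$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:discs} we can fix $k_0$ with
$\sum_{k\le k_0}t_k\lambda^k>2K$. Consider all injective labellings of the discs
counted by $t_1,\dots,t_{k_0}$. In such a disc each triangle has three distinct
edges and no two triangles have the same three edges, so these labellings are
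simple diagrams. Let $X$ be the number of them which are diagrams over $R$. The
letter read along the free side of any such diagram is trivial in $\rtg$. A disc
with $k$ triangles has $(3k+1)/2$ edges, so
\[ \E X=(1+o(1))\sqrt N\sum_{k\le k_0}t_k\lambda^k. \]

Let $D$ and $D'$ be two distinct labelled discs which share a relator or have the
same boundary letter. If they have the same set of relators, then they differ only
in the direction of the free side, and their boundary letters are mutually
inverse. Otherwise we may assume that $j\ge1$ relators of $D'$ do not occur in
$D$. Call the corresponding triangles of $D'$, and the generators of $D'$ which do
not occur in $D$, new. Some side of a new triangle carries a generator of $D$.
This follows from the connectedness of $D'$ if a relator is shared, and otherwise
we can take the free side. Each new generator occupies two sides of new triangles,
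unless it is the boundary generator of $D'$. So there are at most $3j/2$ new
generators, and at most $(3j-1)/2$ if the boundary letters coincide.

The number of ways in which two discs can overlap is bounded in terms of $k_0$.
Hence, among the discs counted by $X$, the expected number of pairs sharing a
relator is $O(\sqrt N)$, and the expected number of pairs with the same boundary
letter is $O(1)$. The first bound gives $\operatorname{Var}X=O(\sqrt N)$. By the
inequalities of Chebyshev and Markov, a.a.s.\ there are $(1+o(1))\E X$ distinct
boundary letters.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}(i)]
By monotonicity we may select the words in three independent rounds, with
probabilities $p_1=(c_*+\eps/2)n^{-3/2}$ and $p_2=p_3=\eps n^{-3/2}/4$. By
Lemma~\ref{lem:kill}, after the first round there is a.a.s.\ a set $Z$ of
$\lceil8\sqrt n/\eps\rceil$ trivial letters.

Define a graph on the $(1-o(1))n$ generators not involved in $Z$ by joining $s_i$
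to $s_j$, where $i<j$, if the second round selects $zs_is_j^{-1}$ for some
$z\in Z$. Its edges appear independently with probability $(2+o(1))/n$. So a.a.s.\
it has a component $U$ with $\Omega(n)$ vertices (see~\cite{JLR}), and all
elements of $U$ are equal in the group.

The third round a.a.s.\ selects a word $abd^{-1}$ with distinct $a,b,d\in U$,
which makes all elements of $U$ trivial. For a given generator $s\notin U$, it
selects a word $sab$ with $a,b\in U$ with probability $1-e^{-\Omega(\sqrt n)}$.
Hence a.a.s.\ every generator is trivial.
\end{proof}

\section{Proof of Theorem~\ref{th1}(ii)}\label{sec3}

For a surface $\Sigma$ let $|\Sigma|$, $b(\Sigma)$ and $v(\Sigma)$ denote the
numbers of its triangles, free sides and interior vertices. There are $b(\Sigma)$
boundary vertices and $(3|\Sigma|+b(\Sigma))/2$ edges, so the Euler characteristic
is
\begin{equation}\label{eq:euler}
\chi(\Sigma)=v(\Sigma)-\tfrac12|\Sigma|+\tfrac12b(\Sigma).
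\end{equation}
A connected surface with $h$ boundary circles has \textit{Euler genus}
$2-\chi-h$. In general $g(\Sigma)$ denotes the sum of the Euler genera of the
components, and $\Sigma$ is \textit{planar} if $g(\Sigma)=0$. The
\textit{complexity} of $\Sigma$ is
\[ \xi(\Sigma)=b(\Sigma)+g(\Sigma)+\#\{\text{components of }\Sigma\}. \]
To \textit{cut} an interior edge is to unglue its two sides. This deletes an edge
of the embedded dual graph, and so does not increase $g$. Neither does the
deletion of a triangle.

We first show that surfaces of low complexity are not much more numerous than
discs. We use the following result from~\cite{GHT}.

\begin{theorem}[Gilbert, Hutchinson, Tarjan]\label{th:sep}
Every graph on $k$ vertices which embeds in the orientable surface with $h$
handles has a set of $O(\sqrt{(h+1)k})$ vertices whose removal leaves no component
with more than $2k/3$ vertices.
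\end{theorem}

\begin{lemma}\label{lem:cut}
Let $K\ge1$. In a surface with $k$ triangles and Euler genus $g$ one can cut
$O\big(k/\sqrt K+\sqrt{gk}\log(k+2)\big)$ edges so that each remaining component
has at most $K$ triangles. The implied constant is absolute.
\end{lemma}

\begin{proof}
Assume first that the surface is orientable. Given a connected piece with $k'>K$
triangles and Euler genus $g'$, apply Theorem~\ref{th:sep} to its dual graph and
cut all interior edges of the triangles in the separator. These
$O(\sqrt{g'k'}+\sqrt{k'})$ cuts leave pieces with at most $2k'/3$ triangles.
Repeat as long as some piece has more than $K$ triangles. For each $i\ge0$, the
pieces with $(3/2)^iK<k'\le(3/2)^{i+1}K$ met in this process are pairwise
disjoint, so their sizes add up to at most $k$ and their Euler genera to at most
$g$. By the Cauchy--Schwarz inequality they account for
$O\big(\sqrt{gk}+k/\sqrt{(3/2)^iK}\big)$ cuts. It remains to sum over the
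$O(\log(k+2))$ relevant values of $i$.

In general, apply this to the orientation double cover, which has $2k$ triangles
and Euler genus at most $2g$, and cut the images of the edges cut there. Each
resulting component is covered by a connected surface lying in a single piece of
the cover, so it has at most $K$ triangles.
\end{proof}

\begin{lemma}\label{lem:count}
For every $\gamma>1/\lambda_*$ there is a constant $A_0$ such that, for all
$k,\xi\ge1$, there are at most
\[ \gamma^k\exp\big(A_0\,\xi\log^5(k+2)\big) \]
isomorphism types of fold-free surfaces with $k$ triangles and complexity~$\xi$.
\end{lemma}

\begin{proof}
Fix $\gamma_0$ with $1/\lambda_*<\gamma_0<\gamma$, so that $t_j=O(\gamma_0^j)$ by
Lemma~\ref{lem:discs}. Put $\ell=\log(k+2)$.

Let $P$ be a connected planar fold-free surface with $k'\le k$ triangles and
$b'\ge1$ free sides. Close each boundary circle of length at least two with a
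cone, and each boundary circle of length one with the disc counted by $t_3=1$. The
result is a fold-free sphere with at most $k'+3b'$ triangles. In its dual map,
subdivide the edge dual to some free side of $P$ and attach a root leaf to the new
vertex. This gives a disc counted by $t_j$, for some $j\le k'+4b'\le13k$, from
which $P$ is obtained by deleting at most $4b'$ triangles. So the number of
possibilities for $P$ is at most
\begin{equation}\label{eq:piece}
\gamma_0^{k'}e^{O(b'\ell)}.
\end{equation}

Now let $\Sigma$ be a fold-free surface with $k$ triangles and complexity $\xi$.
Apply Lemma~\ref{lem:cut} with $K=\ell^4$. At most $\xi$ of the pieces are
non-planar; cut these into single triangles. At most $\xi$ of the pieces are
spheres; cut one edge in each. Now every piece is planar and has a free side. As
$\ell\sqrt{\xi k}\le\xi\ell^4+k/\ell^2$, the total number of free sides is at most
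some $f=O(\xi\ell^4+k/\ell^2)$ depending only on $k$ and $\xi$.

There are at most $f$ pieces, so the list of their parameters $(k',b')$ can be
chosen in at most $(3k^2+1)^f$ ways. By \eqref{eq:piece}, the pieces themselves
can then be chosen in at most $\gamma_0^ke^{O(f\ell)}$ ways, and they can be glued
together in at most $(6k+1)^f$ ways. In total we get at most
$\gamma_0^k\exp(O(\xi\ell^5+k/\ell))$ surfaces. The lemma follows, since the term
$O(k/\ell)$ is at most $k\log(\gamma/\gamma_0)+O(1)$.
\end{proof}

For the rest of the paper we assume that $p\le(c_*-\eps)n^{-3/2}$ and that $n$ is
large. Fix constants $\gamma>1/\lambda_*$ and $\eta>0$ such that
$\gamma\lambda\le e^{-\eta}$. Implied constants may depend on $\eps$. Put
\[ M=\lceil\log^3n\rceil,\qquad L=\log\log n. \]
For a set $Y$ of relators, let $\gen(Y)$ be the number of generators other than
$s_1$ and $s_2$ which occur in $Y$, and let
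\[ x(Y)=\gen(Y)-\tfrac32|Y|. \]
For a simple diagram $\Sigma$ with set of relators $Y$ we write $x(\Sigma)=x(Y)$.
A simple diagram over $R$ is \textit{exceptional} if it is closed and connected
and has $\chi\ge0$. Let $R_0$ be the set of relators which occur in exceptional
diagrams. The next lemma is the only place in this section where randomness is
used.

\begin{lemma}\label{lem:random}
There is a constant $A$ such that a.a.s.\ the following holds.
\begin{enumerate}
\item[(i)] If $\Sigma$ is a simple diagram over $R$ with $|\Sigma|\le2M$ whose
interior edges carry distinct generators, then
\begin{equation}\label{eq:first}
x(\Sigma)\log N\ge\eta|\Sigma|-AL^5\xi(\Sigma).
\end{equation}
\item[(ii)] We have $|R_0|\le L$. Neither $s_1$ nor $s_2$ occurs in $R_0$, and
every generator which occurs in $R_0$ does so on exactly two sides.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a fold-free surface with $k\le2M$ triangles and complexity $\xi$. We count its
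labellings in which the interior edges get distinct generators and exactly $q$
generators other than $s_1,s_2$ are used. List the edges, the interior ones first.
For each free side, record whether its generator has appeared earlier and, if so,
on which edge, together with the direction of the side. For each of $s_1,s_2$,
record where and in which direction it first appears, if at all. It remains to
label $q$ edges, so there are at most $(6k+1)^{\xi+2}N^q$ such labellings.

By Lemma~\ref{lem:count}, and since $\log M=O(L)$, the expected number of labelled
surfaces with parameters $k,\xi,q$ which are simple diagrams over $R$ is at most
\[ \gamma^ke^{A_1L^5\xi}N^q(\lambda N^{-3/2})^k
\le\exp\big((q-\tfrac32k)\log N-\eta k+A_1L^5\xi\big) \]
for some constant $A_1$. Let $A=A_1+1$. If the parameters violate
\eqref{eq:first}, this bound is at most $e^{-L^5\xi}$. The sum over $k\le2M$,
$q\le6M$ and $\xi\ge1$ is $O(M^2e^{-L^5})=o(1)$, which proves~(i).

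Applying (i) to a diagram in which no sides are glued, so that
$\xi(\Sigma)=4|\Sigma|$, we get
\begin{equation}\label{eq:crude}
x(Y)\ge-\frac{4AL^5}{\log N}\,|Y|\qquad\text{for all }Y\subseteq R
\text{ with }|Y|\le2M.
\end{equation}

An exceptional diagram with $k$ triangles has $3k/2$ edges and complexity at most
three. By Lemma~\ref{lem:count}, the expected number of such labelled surfaces is
at most
\begin{equation}\label{eq:tail}
3\exp\big(-\eta k+3A_0\log^5(k+2)\big).
\end{equation}
Thus $\E|R_0|=O(1)$, and a.a.s.\ $|R_0|\le L$. Then \eqref{eq:crude} gives
$x(R_0)>-1/2$, and so $x(R_0)\ge0$, because $2x(R_0)$ is an integer. On the other
hand, each generator which occurs in $R_0$ occupies at least two of its $3|R_0|$
sides. These two facts imply~(ii).
\end{proof}

From now on we assume that $R$ satisfies the conclusions of
Lemma~\ref{lem:random}. Gluing the two sides which carry each generator of $R_0$,
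we obtain a closed, injectively labelled diagram $\Sigma_0$, possibly empty, whose
components are precisely the exceptional diagrams. Note that $x(R_0)=0$ and
$\xi(\Sigma_0)\le3L$. Let $F$ consist of $s_1$, $s_2$ and the generators which
occur in $R_0$. For a diagram $D$, let $\beta(D)$ be the number of its free sides
whose generators lie outside $F$.

Each side of a triangle in a diagram is a copy of one of the three sides of a
relator, which we call its \textit{type}. A diagram is \textit{reduced} if no two
sides of the same type are glued. The following lemma is the core of the proof.

\begin{lemma}\label{lem:local}
Every planar reduced diagram $D$ over $R\setminus R_0$ with $|D|\le M$ satisfies
$\beta(D)\ge\eta|D|/\log N$.
\end{lemma}

\begin{proof}
Write $m=|D|$ and $\beta=\beta(D)$, and suppose that $\beta<\eta m/\log N$. Let
$m(r)$ be the number of triangles of $D$ which carry the relator $r$. We call this
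the multiplicity of $r$, and also of each of its three types. For
$1\le j\le\max_rm(r)$ put
\[ Y_j=\{r:\ m(r)\ge j\},\qquad x_j=x(Y_j\cup R_0). \]
Then $\sum_j|Y_j|=m$ and, as $x(R_0)=0$,
\begin{equation}\label{eq:xj}
x_j=\#\{a\in S\setminus F:\ a\text{ occurs in }Y_j\}-\tfrac32|Y_j|.
\end{equation}
The set $Y_j\cup R_0$ has at most $\min\{2M,2L|Y_j|\}$ elements, so
\eqref{eq:crude} gives
\begin{equation}\label{eq:delta}
x_j\ge-\delta|Y_j|,\qquad\text{where }\delta=8AL^6/\log N.
\end{equation}

\textit{Step 1. Most sides belong to the two most frequent types of their
generator.} For each generator $a\notin F$ which occurs in $D$, order the types of
$D$ carrying $a$ so that their multiplicities are $m_{a,1}\ge m_{a,2}\ge\cdots$.
Put
\[ \nu_a=\sum_{i\ge2}m_{a,i},\qquad\rho_a=\sum_{i\ge3}m_{a,i},\qquad
\rho=\sum_a\rho_a. \]
Let $\beta_a$ be the number of free sides of $D$ which carry $a$, and let $\sigma$
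be the number of all sides in $D$ which carry a generator from $F$. Since $D$ is
reduced, a side of the first type is either free or glued to a side of another
type. Hence
\begin{equation}\label{eq:reduced}
m_{a,1}\le\nu_a+\beta_a.
\end{equation}

Let $\phi$ be a function on $[0,3M]$ with $\phi(0)=0$ and $\phi(t)\ge t$. Multiply
\eqref{eq:xj} by $2(\phi(j)-\phi(j-1))$ and sum over $j$. A generator $a\notin F$
occurs in $Y_j$ exactly when $j\le m_{a,1}$, so the right-hand side becomes
$2\sum_a\phi(m_{a,1})-3\sum_r\phi(m(r))$. The last term is a sum over all types,
to which the types with generators in $F$ contribute at least $\sigma$. Therefore
\begin{equation}\label{eq:phi}
2\sum_j\big(\phi(j)-\phi(j-1)\big)x_j
\le\sum_a\Big(\phi(m_{a,1})-\sum_{i\ge2}\phi(m_{a,i})\Big)-\sigma.
\end{equation}
For $\phi(t)=t$, together with \eqref{eq:reduced}, this gives
\begin{equation}\label{eq:linear}
2\sum_jx_j\le\beta,
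\end{equation}
which is essentially Ollivier's inequality.

Next take $\phi(t)=t\log(3eM/t)$. On $[0,3M]$ this function is increasing and
concave, so its increments $\phi(j)-\phi(j-1)$ lie between $0$ and
$\phi(1)=O(L)$. By \eqref{eq:reduced},
\[ \phi(m_{a,1})\le\phi(\nu_a)+\phi(1)\beta_a. \]
Moreover, $m_{a,i}\le\nu_a/2$ for $i\ge3$, and so
\[ \sum_{i\ge2}\phi(m_{a,i})
=\phi(\nu_a)+\sum_{i\ge2}m_{a,i}\log\frac{\nu_a}{m_{a,i}}
\ge\phi(\nu_a)+\rho_a\log2. \]
Thus the right-hand side of \eqref{eq:phi} is at most
$\phi(1)\beta-\rho\log2-\sigma$. By \eqref{eq:delta}, the left-hand side is at
least $-2\phi(1)\delta m$. We conclude that
\begin{equation}\label{eq:rho}
\sigma+\rho\log2\le\phi(1)(\beta+2\delta m)=O(L^7m/\log n).
\end{equation}

\textit{Step 2. The sets $Y_j$ form surfaces of low complexity.} Take one triangle
for each relator in $Y_1$. For each $a\notin F$ which has at least two types, glue
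the first type to the second, respecting their directions. This gives a simple
diagram $\Sigma_1$, whose interior edges carry distinct generators from
$S\setminus F$. Let $\Sigma_j$ be obtained from $\Sigma_1$ by deleting the
triangles outside $Y_j$.

Call an interior edge of $D$ \textit{faithful} if the types of its two sides are
glued to each other in $\Sigma_1$. Let $D'$ be obtained from $D$ by cutting all
the other interior edges, and put $B=b(D')$. Since $D$ is reduced, an unfaithful
interior edge carrying $a\notin F$ has a side whose type is neither the first nor
the second. So, by \eqref{eq:rho},
\begin{equation}\label{eq:B}
B\le\beta+\sigma+2\rho=O(L^7m/\log n).
\end{equation}

We claim that
\begin{equation}\label{eq:compare}
\sum_{j\ge1}b(\Sigma_j)\le B\qquad\text{and}\qquad
\sum_{j\ge1}v(\Sigma_j)\ge v(D').
\end{equation}
A type of multiplicity $m'$ which is free in $\Sigma_1$ contributes $m'$ to the
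first sum, and all its $m'$ copies are free in $D'$. Two types of multiplicities
$m'\ge m''$ which are glued in $\Sigma_1$ contribute $m'-m''$, and at least this
many copies of the former are free in $D'$. This proves the first inequality.

For the second, consider the map $D'\to\Sigma_1$ which sends each triangle to its
relator. It sends the two sides of each interior edge to the two sides of an
interior edge. Hence the walk around an interior vertex $u$ of $D'$ is mapped to a
walk which goes one or more times around an interior vertex $\bar u$ of
$\Sigma_1$. Fix $\bar u$, and choose a corner at $\bar u$ whose relator $r$ has
the least multiplicity. Every interior vertex $u$ above $\bar u$ contains one of
the $m(r)$ copies of this corner, so there are at most $m(r)$ such vertices. On
the other hand, $\bar u$ is an interior vertex of $\Sigma_j$ for all $j\le m(r)$.
This proves \eqref{eq:compare}.

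The surface $D'$ is planar and has at most $B$ boundary circles, so
$\chi(D')\ge-B$. By \eqref{eq:euler}, $\frac12m-v(D')\le\frac32B$. Using
\eqref{eq:euler} again, and then \eqref{eq:compare}, we get
\[ \sum_{j\ge1}\big(2b(\Sigma_j)-\chi(\Sigma_j)\big)
=\sum_{j\ge1}\big(\tfrac32b(\Sigma_j)+\tfrac12|Y_j|-v(\Sigma_j)\big)\le3B. \]
Every component of $\Sigma_j$, where $j\ge1$, satisfies $\xi\le4(2b-\chi)$.
Indeed, if $b\ge1$, then $2b-\chi\ge2b+g-1\ge b+g\ge\xi/2$. If $b=0$, then the
component is a closed simple diagram over $R\setminus R_0$, so it is not
exceptional; hence $g\ge3$ and $\xi=g+1\le4(g-2)=-4\chi$. Consequently,
\begin{equation}\label{eq:xi}
\sum_{j\ge1}\xi(\Sigma_j)\le12B.
\end{equation}

\textit{Step 3. Conclusion.} For $j\ge1$, the disjoint union of $\Sigma_j$ and
$\Sigma_0$ satisfies the assumptions of Lemma~\ref{lem:random}(i), and its
complexity is at most $\xi(\Sigma_j)+3L\le4L\xi(\Sigma_j)$. Thus
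\[ x_j\log N\ge\eta|Y_j|-4AL^6\xi(\Sigma_j). \]
Summing over $j$ and using \eqref{eq:linear}, \eqref{eq:xi} and \eqref{eq:B}, we
arrive at
\[ \tfrac12\beta\log N\ge\eta m-48AL^6B=\big(\eta-O(L^{13}/\log n)\big)m. \]
For large $n$ this contradicts the assumption $\beta\log N<\eta m$.
\end{proof}

\begin{lemma}\label{lem:global}
In every planar reduced diagram $D$ over $R$, at most $2\eta^{-1}\beta(D)\log N$
triangles carry relators from $R\setminus R_0$.
\end{lemma}

\begin{proof}
All generators of $R_0$ lie in $F$, so deleting the triangles which carry relators
from $R_0$ does not change $\beta(D)$. Let $m$ be the number of remaining
triangles. By Lemma~\ref{lem:cut} with $g=0$, we can cut $O(m/\sqrt M)$ edges so
that every piece has at most $M$ triangles. Adding up the inequalities of
Lemma~\ref{lem:local} over the pieces, we get
\[ \beta(D)+O\big(m/\log^{3/2}n\big)\ge\eta m/\log N, \]
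and the assertion follows for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}(ii)]
For a word $w$, let $\|w\|$ be the number of its letters outside $F\cup F^{-1}$.
Suppose that $w$ is freely reduced and trivial in $\rtg$. By van Kampen's lemma
\cite[Chapter~V]{LS}, $w$ is the boundary word of a reduced van Kampen diagram
$\Delta$. The faces of $\Delta$, glued along their common edges, form a planar
reduced diagram $D$ in our sense. Its free sides correspond to distinct positions
in $w$, so $\beta(D)\le\|w\|$. By Lemma~\ref{lem:global},
\begin{equation}\label{eq:iso}
\#\{\text{faces of }\Delta\text{ with relators outside }R_0\}
\le2\eta^{-1}\|w\|\log N.
\end{equation}
In particular, if $\|w\|=0$, then $\Delta$ uses only relators from $R_0$. So the
group
\[ H=\langle F\mid R_0\rangle \]
embeds in $\rtg$. Since $s_1$ and $s_2$ do not occur in $R_0$, they generate a
free subgroup of rank two in $H$.
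\end{proof}

\section{Proof of Theorem~\ref{th2}}\label{sec4}

We keep the notation of Section~\ref{sec3}. First we show that the exceptional
diagrams decide whether the group is hyperbolic and whether it has torsion.

\begin{lemma}\label{lem:structure}
Suppose that $R$ satisfies the conclusions of Lemma~\ref{lem:random} and that $n$
is large. Then the following holds.
\begin{enumerate}
\item[(i)] The group $\rtg$ is hyperbolic relative to $H$, and $H$ is the free
product of a finitely generated free group and the fundamental groups of the
components of $\Sigma_0$.
\item[(ii)] The group $\rtg$ is hyperbolic if and only if no component of
$\Sigma_0$ has $\chi=0$.
\item[(iii)] The group $\rtg$ is torsion-free if and only if no component of
$\Sigma_0$ has $\chi=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The presentation complex of $H$ is obtained from $\Sigma_0$ by identifying all
vertices to one point and adding two loops. This gives the free product
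decomposition. The group $\rtg$ is the quotient of the free product of $H$ and the
free group on $S\setminus F$ by the relators from $R\setminus R_0$. By
\eqref{eq:iso}, this finite presentation relative to $H$ has a linear relative
Dehn function, which is Osin's definition of relative hyperbolicity~\cite{Os}.
This proves~(i).

If some component is a torus or a Klein bottle, then $\Z^2$ embeds in $H$, so
$\rtg$ is not hyperbolic. Otherwise $H$ is a free product of copies of $\Z$ and
$\Z/2\Z$, and hence is hyperbolic. A finitely generated group which is hyperbolic
relative to a hyperbolic subgroup is itself hyperbolic
\cite[Corollary~2.41]{Os}. This proves~(ii).

If some component is a projective plane, then $H$ has an element of order two.
Suppose that there is no such component. Let $R'$ be obtained from $R$ by
discarding one relator from each spherical component of $\Sigma_0$. This does not
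change the group. We claim that no reduced diagram $D$ over $R'$ is a sphere.
Indeed, such a diagram has $\beta(D)=0$, so by Lemma~\ref{lem:global} it uses only
relators from $R_0$. Each generator of $R_0$ has exactly two types there and $D$
is reduced, so the natural map $D\to\Sigma_0$ is a branched covering of some
component $P$. In particular, $D$ uses all relators of $P$, so $P$ is not a sphere
and $\chi(P)=0$. The Riemann--Hurwitz formula now gives $\chi(D)\le0$, a
contradiction.

A presentation with no reduced spherical diagram is called diagrammatically
reducible, and its presentation complex is aspherical~\cite{Ge}. So $\rtg$ has a
two-dimensional classifying space, and is therefore torsion-free
\cite[Chapter~VIII]{Br}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Part (i) follows from Lemmas~\ref{lem:random} and~\ref{lem:structure}. The series
$\mu_0(c)$ and $\mu_1(c)$ converge by Lemma~\ref{lem:count}. They are positive for
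$c>0$: if $a,b,d$ are distinct generators, then the relators $abd$ and $bad$ form
a fold-free torus, while $abd$ and $abd^{-1}$ form a fold-free projective plane.
By Lemma~\ref{lem:structure}, it remains to show that for $j\in\{0,1\}$ the
probability that $\Sigma_0$ has no component with $\chi=j$ tends to
$e^{-\mu_j(c)}$.

Let $\Sigma$ be a closed connected fold-free surface with $\chi(\Sigma)=j$ and $k$
triangles. It has $(1+o(1))N^{3k/2}$ injective labellings. None of them involves
the cube of a letter. Each of them is a simple diagram, since two triangles with
the same relator would be glued along all three sides into a sphere. A relator
other than a cube has no symmetries, so $\Aut\Sigma$ acts freely on these
labellings. Two of them have the same set of relators exactly when they lie in one
orbit. Call these sets the \textit{copies} of $\Sigma$, and let $X_\Sigma$ be the
number of copies contained in $R$. Then
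\[ \E X_\Sigma\to\frac{(12\sqrt2\,c)^k}{|\Aut\Sigma|}. \]
By Lemma~\ref{lem:random}(ii), a.a.s.\ $X_\Sigma$ is, for every $\Sigma$, the
number of components of $\Sigma_0$ isomorphic to $\Sigma$.

Consider a bounded number of distinct copies of fixed surfaces, and suppose that
two of them share a generator. In their union $Y$ every generator occupies at
least two sides. Some generator occupies at least three, since otherwise the
copies would be distinct components of one injectively labelled diagram. So $Y$
involves at most $(3|Y|-1)/2$ generators, and such tuples contribute $O(N^{-1/2})$
to any joint factorial moment of the variables $X_\Sigma$. The tuples of copies
with pairwise disjoint sets of generators contribute, in the limit, the
corresponding product of the means. By the method of moments (see~\cite{JLR}), any
finite number of the $X_\Sigma$ converge jointly to independent Poisson variables.

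Finally, by \eqref{eq:tail}, the probability that some exceptional diagram has
more than $k_0$ triangles tends to $0$ as $k_0\to\infty$, uniformly in $n$. Hence
the number of components of $\Sigma_0$ with $\chi=j$ converges in distribution to
a Poisson variable with mean $\mu_j(c)$.
\end{proof}

We end by noting that our results say nothing about the case $pn^{3/2}\to c_*$,
where $\eta$ can no longer be taken to be a positive constant. We do not know the
width of the critical window, nor whether $\rtg$ can be finite and non-trivial
inside it with probability bounded away from zero.

\end{document}
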